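\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\iso}{\cong}

\begin{document}

\title{Binding Operators and Finite $2$-Groups\\ with Odd Morava $K$-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite group and let $K(n)$ be the $n$-th Morava
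$K$-theory at a prime $p$. Hopkins, Kuhn and Ravenel conjectured that
$K(n)^*(BG)$ is concentrated in even degrees. Kriz and Lee disproved
this for odd $p$, leaving open the case $p=2$.

We show that the conjecture is false for $p=2$. The Sylow $2$-subgroup
of $SL_3(\FF_4)$, which has order $64$, has nonzero odd degree
$K(n)$-cohomology for every $n\geq 2$. By a theorem of Schuster, no
smaller example exists. The proof applies at every prime, to the Sylow
$p$-subgroup of $SL_3(\FF_{p^2})$, and needs no machine computation.

One step of the proof resembles the description, due to Pakianathan and Yal\c c\i n,
of the Bockstein of a lattice by a binding operator. We apply this step to a
five dimensional module (for $p=2$) and its tensor square, which we
extract from the formal group of height two.
\end{abstract}

\section{Introduction}
\label{sect:intro}

The complex $K$-theory of the classifying space of a finite group $G$
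is concentrated in even degrees, by Atiyah's completion theorem. It is
natural to ask whether this persists for the Morava $K$-theories $K(n)$
at a prime $p$. Ravenel \cite{Ravenel} proved that $K(n)^*(BG)$ has
finite rank, and Hopkins, Kuhn and Ravenel \cite{HKR} computed its Euler
characteristic. They conjectured \cite{HKR1} that the odd part
$K(n)^{\rm odd}(BG)$ is always zero. This is true for $n=1$ and for
abelian groups, and it is preserved by wreath products with a cyclic
group of order $p$ (see \cite{HKR} and \cite{Hunton}).

For $p$ odd, the conjecture is false. Kriz \cite{Kriz} showed that the
Sylow $3$-subgroup of $GL_4(\FF_3)$ is a counterexample for $n=2$, and
Kriz and Lee \cite{KrizLee} extended this to the Sylow $p$-subgroup of
$GL_4(\FF_p)$ for all odd $p$ and all $n\geq 2$. For $p=2$, these
examples do not work and, to our knowledge, the conjecture has remained
open. Schuster \cite{Schuster} verified it for all groups of order $32$.

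In this paper we settle the case $p=2$. Our main result is the
following:

\begin{thm}
\label{thm:main}
Let $p$ be any prime, and let $G$ be the group of upper unitriangular
$3\times 3$ matrices over $\FF_{p^2}$. Then $K(n)^{\rm odd}(BG)\neq 0$
for every $n\geq 2$.
\end{thm}

For $p=2$, this group is the central extension
$0\to \FF_4\to G\to \FF_4^2\to 0$ with quadratic map $Q(a,w)=aw$.
Together with Schuster's theorem we obtain:

\begin{cor}
\label{cor:64}
Let $p=2$ and $n\geq 2$. The smallest order of a finite group $G$ with
$K(n)^{\rm odd}(BG)\neq 0$ is $64$.
\end{cor}

For $p$ odd, Theorem~\ref{thm:main} gives counterexamples of nilpotency
class two. Those of Kriz and Lee have class three.

We borrow terminology from the work of Pakianathan and Yal\c c\i n \cite{PY}
on Bockstein closed extensions. Let $W$ and $V$ be elementary abelian
groups. They show that a $W$-module which is an extension of the trivial
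module $V$ by itself is the exponential of a class
$L\in H^1(W,\End(V))$, called a binding operator. They also show that
the action changes the connecting homomorphism by the cup product with
$L$. The first statement describes our groups, and gives the module (ii) below. We take
$W=V=\FF_{p^2}$ and let $L(w)$ be multiplication by $w$, an operator
which cannot be diagonalized over $\FF_p$.

\begin{thm}
\label{thm:extensions}
Let $W=\FF_{p^2}$, and let $A$ be one of the following $W$-modules:\\
(i) $A=\FF_{p^2}\oplus\FF_{p^2}$, where $w$ acts by
$(a,b)\mapsto (a,b+wa)$.\\
(ii) $p=2$ and $A=\ZZ[\omega]/4$, where $\omega^2+\omega+1=0$ and $w$
acts as multiplication by $1+2w$.\\
Then for every extension $0\to A\to G\to W\to 0$ inducing this action,
split or not, we have $K(n)^{\rm odd}(BG)\neq 0$ for all $n\geq 2$.
\end{thm}

An analogue of the second statement appears in our proof. The
evenness of $K(n)^*(BG)$ imposes a condition on an integral
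$W$-lattice, obtained from the Morava $E$-theory of $BA$. We never
determine this lattice. We only find one direct summand of its reduction
modulo $p$, namely the fourth syzygy of the trivial module. Whatever the
lattice is, its Bockstein on this summand is governed by a binding
operator $\ell\in H^1(W)$. Evenness then forces the equation
$\beta(f)=\ell f$ for \emph{every} class $f$ of degree two, which is
impossible.

In Section~\ref{sect:binding}, we carry out this algebraic argument. In
Section~\ref{sect:even}, we derive the condition imposed by evenness.
The first step there is a form of the criterion of Kriz \cite{Kriz} for
extensions with cyclic quotient. We combine it with a transfer, which
removes the need to compute the cohomology of any nonabelian subgroup.

In Section~\ref{sect:height2}, we find the required summand. The formal
group of height two has multiplication by $\FF_{p^2}$ on its
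$p$-torsion, and this diagonalizes $L$. Each of the two eigenvalues
contributes a second syzygy of the trivial module. The closest earlier
work on modules of this kind is that of Leary and Schuster \cite{LS},
who studied, partly by computer, when the Morava $K$-theory of an
elementary abelian group is a permutation module for its automorphisms.
To treat all $n\geq 2$ at once, we restrict to a point of height two in
the deformation space. This device comes from character theory (see
\cite{HKR} and \cite{BS}).

In Section~\ref{sect:proofs}, we prove the results stated above and
list some questions which we leave open.

\section{Preliminaries and Definitions}
\label{sect:prelim}

Throughout the paper $p$ is a prime, $q=p^2$, $n\geq 2$, and $W$ is the
additive group of $\FF_q$. Inside a group ring we write $W$
multiplicatively. For a subgroup $C\leq W$, we write $N_C$ for the sum
of the elements of $C$.

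We first recall some facts on Tate cohomology (see \cite[Chapter
VI]{Brown} and \cite[Chapter XII]{CE}). Let $k$ be a field of
characteristic $p$, and let $\beta$ denote the $k$-linear extension of
the Bockstein operator to $\hH^*(W,k)=\hH^*(W,\FF_p)\otimes k$. Let
$s_1,s_2$ be a basis of $H^1(W,\FF_p)$. Then $H^*(W,k)$ is
$k[s_1,s_2]$ for $p=2$, and $\Lambda(s_1,s_2)\otimes k[\beta s_1,\beta
s_2]$ for $p$ odd. We will use the following:

\medskip
\noindent
(T1) If $0\neq s\in H^1(W,\FF_p)$, then $\beta(s)$ is a nonzero divisor
in $H^*(W,k)$. Also $\beta(s_1s_2)\neq 0$.\\
(T2) The product $\hH^{-1-i}(W,k)\times \hH^i(W,k)\to \hH^{-1}(W,k)\iso
k$ is a perfect pairing.\\
(T3) The operator $\beta$ is zero on $\hH^{-2}(W,k)$, because
$\hH^{-1}(W,\ZZ)=0$.
\medskip

We write $\Omega^jk$ for the $j$-th syzygy in a minimal free resolution
of $k$ over $kW$. Up to isomorphism, it is unchanged by twisting with an
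automorphism of $W$. By dimension shifting, $\hH^*(W,\Omega^jk)$ is a
free $\hH^*(W,k)$-module on one generator of degree $j$. By Schanuel's
lemma,
\begin{equation}
\label{eqn:syzygy}
\Omega^2k\otimes\Omega^2k\iso \Omega^4k\oplus(\text{a free module}).
\end{equation}

Next we recall the exponential of \cite[Lemma 4.3]{PY}. Given an exact
sequence of abelian groups $0\to V\xrightarrow{\,i\,}A
\xrightarrow{\,r\,}V\to 0$ and a homomorphism $L:W\to\End(V)$, we let
$w\in W$ act on $A$ by $1+i\circ L(w)\circ r$. We call $L$ the {\bf
binding operator} of the resulting module.

\begin{ex}
\label{ex:L}
Both modules in Theorem~\ref{thm:extensions} arise in this way from
$V=\FF_q$ and $L(w)v=wv$. For $p=2$, in the basis $\{1,\omega\}$, we have
$$L=\left[\begin{matrix}s_1&s_2\cr s_2&s_1+s_2\end{matrix}\right]
\qquad\text{and}\qquad
\beta(L)+L^2=\left[\begin{matrix}s_2^2&0\cr 0&s_2^2\end{matrix}\right].$$
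So the obstruction to diagonalizability found in \cite[Lemma 5.3]{PY}
is nonzero.
\end{ex}

Now let $E$ be the Morava $E$-theory of height $n$. Its coefficient ring
is $E^*=E^0[u^{\pm1}]$ with $|u|=-2$, where $E^0$ is the power series
ring in $u_1,\dots,u_{n-1}$ over the Witt vectors of $\FF_{p^n}$. Its
formal group law over $E^0$ satisfies
$$[p](x)\equiv u_ix^{p^i}\pmod{p,u_1,\dots,u_{i-1},x^{p^i+1}}$$
for $1\leq i\leq n$, where $u_n$ is a unit. We say that a finite group
$G$ is {\bf even} if $K(n)^{\rm odd}(BG)=0$. We quote two results.

\medskip
\noindent
(E1) If $G$ is even, then $E^*(BG)$ is a finitely generated free
$E^*$-module concentrated in even degrees (see \cite[Proposition
8.4]{HS} and \cite[Section 3]{Strickland}).\\
(E2) The group $A=(\ZZ/p^e)^m$ is even, and
$$E^0(BA)=E^0[[x_1,\dots,x_m]]/\bigl([p^e](x_1),\dots,[p^e](x_m)\bigr),$$
where the $x_i$ are the Euler classes of a basis of characters. An
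automorphism of $A$ sends each $x_i$ to the corresponding formal linear
combination of the $x_j$ (see \cite[Section 5]{HKR}).
\medskip

From now on we put $S=E^0/(u_1)$, and we let $k$ be an algebraic
closure of the field of fractions of the domain $S/p$. Note that $k$ is
flat over $S/p$, and that the image in $k$ of the formal group law of $E$
has height exactly two.

Let $\Gamma$ be the Honda formal group of height two over $k$. Its law
$F$ is the reduction modulo $p$ of the law with logarithm
$\sum_{i\geq0}x^{q^i}/p^i$. We have $[p](x)=x^q$, and every monomial of
$F$ has degree congruent to $1$ modulo $q-1$. By Lazard's theorem, every
one dimensional formal group of height two over $k$ is isomorphic to
$\Gamma$ (see \cite[Appendix A2]{Green}).

\begin{defn}
For $A\iso(\ZZ/p^e)^m$, let $T(A)$ be the ring of functions on the finite
group scheme $A\otimes\Gamma[p^e]$ over $k$, regarded as a module for
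$\Aut(A)$.
\end{defn}

\begin{lem}
\label{lem:localfactor}
The module $T(A)$ is a direct summand of $E^0(BA)\otimes_{E^0}k$.
\end{lem}

\begin{proof}
By Weierstrass preparation, $[p^e](x)$ is a unit of $E^0[[x]]$ times a
monic polynomial $g(x)$. So $E^0(BA)\otimes k$ is the artinian ring
$k[x_1,\dots,x_m]/(g(x_1),\dots,g(x_m))$. Its localization at the
augmentation ideal $(x_1,\dots,x_m)$ is a direct factor, and the
corresponding idempotent is fixed by $\Aut(A)$. This factor is
$$k[[x_1,\dots,x_m]]/\bigl([p^e](x_1),\dots,[p^e](x_m)\bigr),$$
and the map to it from $E^0(BA)$ is given by applying $E^0\to k$ to the
coefficients. Hence $\Aut(A)$ acts on it by formal linear substitutions
for a formal group law of height two over $k$. By Lazard's theorem, it
is isomorphic to $T(A)$.
\end{proof}

\section{Binding Operators for Syzygies}
\label{sect:binding}

In this section $M$ denotes an $SW$-module with no $p$-torsion, and
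$M_k=M\otimes_Sk$. We fix a subgroup $C\leq W$ of order $p$, and we let
$t\in H^2(W,\ZZ)$ be the inflation of a generator of $H^2(W/C,\ZZ)$. Its
reduction modulo $p$, also denoted by $t$, is the Bockstein of a nonzero
class in $H^1(W,\FF_p)$. We will prove the following:

\begin{thm}
\label{thm:algebra}
If $\Omega^4k$ is a direct summand of $M_k$, then
$t\cdot\hH^{-1}(W,M)\neq0$.
\end{thm}

We begin by describing the Bockstein of $M$. The sequence
$0\to M/p\to M/p^2\to M/p\to0$ gives an $S/p$-linear operator $\beta_M$
of degree one on $\hH^*(W,M/p)$. Its values are reductions of classes in
$\hH^*(W,M)$. Since $k$ is flat over $S/p$, we can extend $\beta_M$
linearly to
$$\hH^*(W,M/p)\otimes_{S/p}k=\hH^*(W,M_k).$$
Lifting cocycles to cochains with values in $\ZZ$ and in $M$, we get the
usual rule
\begin{equation}
\label{eqn:leibniz}
\beta_M(cz)=\beta(c)z+(-1)^{|c|}c\,\beta_M(z)
\end{equation}
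for $c\in\hH^*(W,\FF_p)$ and $z\in\hH^*(W,M/p)$. By linearity it also
holds over $k$.

When $W$ acts trivially on $M/p$, the operator $\beta_M$ is the sum of
$\beta$ and the product with a binding operator \cite[Propositions 4.4
and 4.5]{PY}. The next lemma extends this to syzygies. The summand in it
is not assumed to lift to a summand of $M$.

\begin{lem}
\label{lem:binding}
Let $\iota:\Omega^jk\to M_k$ and $\pi:M_k\to\Omega^jk$ be maps of
$kW$-modules with $\pi\iota=1$, and let $g$ be a generator of
$\hH^*(W,\Omega^jk)$ of degree $j$. Then there is a class $\ell\in
H^1(W,k)$ such that
$$\pi_*\beta_M\iota_*(cg)=\bigl(\beta(c)+(-1)^{|c|}c\,\ell\bigr)g$$
for all homogeneous $c\in\hH^*(W,k)$.
\end{lem}

\begin{proof}
The class $\pi_*\beta_M\iota_*(g)$ has degree $j+1$, so it equals
$\ell g$ for some $\ell\in H^1(W,k)$. Now apply
Equation~\ref{eqn:leibniz} with $z=\iota_*(g)$, and use that $\iota_*$
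and $\pi_*$ are linear over $\hH^*(W,k)$.
\end{proof}

We call $\ell$ the {\bf binding operator of the summand}. We can now
prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
Assume that $t\cdot\hH^{-1}(W,M)=0$. Then $t\beta_M$ vanishes on
$\hH^{-2}(W,M/p)$, and hence on $\hH^{-2}(W,M_k)$. Let $\ell$ be the
binding operator of the summand $\Omega^4k$. For $c\in\hH^{-6}(W,k)$,
the class $cg$ has degree $-2$, so Lemma~\ref{lem:binding} gives
\begin{equation}
\label{eqn:vanish}
t\bigl(\beta(c)+c\,\ell\bigr)=0.
\end{equation}
Let $f\in H^2(W,k)$. The class $ctf$ has degree $-2$ and $\beta(t)=0$,
so by (T3) we have
$$0=\beta(ctf)=\beta(c)\,tf+c\,t\,\beta(f).$$
Multiplying Equation~\ref{eqn:vanish} by $f$ and subtracting, we get
$c\,t\,(\ell f-\beta(f))=0$. This holds for all $c\in\hH^{-6}(W,k)$, so
(T2) gives $t(\ell f-\beta(f))=0$ in $H^5(W,k)$. By (T1), we conclude
that
$$\beta(f)=\ell f\qquad\text{for all } f\in H^2(W,k).$$
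Taking $f=t$, we find $\ell=0$. Taking $f=s_1s_2$, we then find
$\beta(s_1s_2)=0$, which contradicts (T1).
\end{proof}

\begin{rem}
\label{rem:omega2}
A summand $\Omega^2k$ would not be enough. The second syzygy $M$ of the
trivial $SW$-module $S$ has $\hH^1(W,M)\iso\hH^{-1}(W,S)=0$.
\end{rem}

\section{Even Extensions}
\label{sect:even}

Throughout this section $1\to A\to G\to W\to1$ is an extension of finite
groups in which $A$ is even. Inner automorphisms act trivially on
cohomology, so
$$M=E^0(BA)/u_1E^0(BA)$$
is an $SW$-module. By (E1), it has no $p$-torsion. Let $C$ and $t$ be as
in Section~\ref{sect:binding}, and fix an element $\sigma\in W$ not in
$C$. The main result of this section is the following:

\begin{thm}
\label{thm:criterion}
If $G$ is even, then $t\cdot\hH^{-1}(W,M)=0$. In particular, if
$\Omega^4k$ is a direct summand of $E^0(BA)\otimes_{E^0}k$, then $G$ is
not even.
\end{thm}

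Let $h$ be the $E$-module spectrum defined as the cofiber of
$u_1:E\to E$. If $P$ is an even finite group, then (E1) shows that
$h^1(BP)=0$ and that $h^0(BP)=E^0(BP)/u_1E^0(BP)$ is torsion-free as an
abelian group. In particular $M=h^0(BA)$. Let $H\leq G$ be the preimage
of $C$. The group $G/H$ is generated by $\sigma$, and it acts on
$h^*(BH)$. The following lemma is a version of one half of Kriz's
criterion \cite{Kriz}.

\begin{lem}
\label{lem:coinvariants}
If $G$ is even, then the abelian group $h^0(BH)/(\sigma-1)h^0(BH)$ is
torsion-free.
\end{lem}

\begin{proof}
Let $G$ act on $S^1$ through a character with kernel $H$, and put
$Y=EG\times_GS^1$. This is the unit circle bundle of a complex line
bundle over $BG$. Since $h$ is a module over the complex oriented ring
spectrum $E$, we have a Gysin sequence
$$h^1(BG)\to h^1(Y)\to h^0(BG).$$
The first group is zero and the last is torsion-free, so $h^1(Y)$ is
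torsion-free.

The space $Y$ also fibers over the circle $S^1/G$, with fiber $BH$ and
with monodromy a generator of $G/H$. The Wang sequence of this fibration
embeds $h^0(BH)/(\sigma-1)h^0(BH)$ in $h^1(Y)$.
\end{proof}

We do not know $h^0(BH)$ as a module, but the norm map $N_C$ on $M$
factors through it. This gives a condition on $M$ alone.

\begin{lem}
\label{lem:norm}
Suppose that $G$ is even. If $m\in M$ satisfies $N_Wm=0$, then
$N_Cm=(\sigma-1)m'$ for some $m'\in M^C$.
\end{lem}

\begin{proof}
The transfer $\tr:M\to h^0(BH)$ and the restriction
$\res:h^0(BH)\to M$ commute with the action of $W$, where $C$ acts
trivially on $h^0(BH)$. So the image of $\res$ lies in $M^C$. By the
double coset formula, $\res\circ\tr=N_C$.

Modulo $(\sigma-1)h^0(BH)$, we have $\tr(wm)\equiv\tr(m)$ for every
$w\in W$, and hence
$$p^2\tr(m)\equiv\tr(N_Wm)=0.$$
By Lemma~\ref{lem:coinvariants}, we have $\tr(m)=(\sigma-1)a$ for some
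$a\in h^0(BH)$. Now take $m'=\res(a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $I$ be the augmentation ideal of $\ZZ[W/C]$. Consider the exact
sequences
$$0\to I\to\ZZ[W/C]\to\ZZ\to0,\qquad
0\to\ZZ\to\ZZ[W/C]\xrightarrow{\ \sigma^{-1}-1\ }I\to0.$$
Their splice represents a unit multiple of $t$. They remain exact after
tensoring with $M$, and we give the tensor products the diagonal action.
Up to a unit, multiplication by $t$ is then the composite of the
connecting homomorphisms
$$\hH^{-1}(W,M)\xrightarrow{\ \delta_1\ }\hH^0(W,I\otimes M)
\xrightarrow{\ \delta_2\ }\hH^1(W,M).$$

A class in $\hH^{-1}(W,M)$ is represented by an element $m$ with
$N_Wm=0$. Its image under $\delta_1$ is represented by
$$N_W(1\otimes m)=\sum_{i=0}^{p-1}\sigma^i\otimes\sigma^iN_Cm.$$
Choose $m'$ as in Lemma~\ref{lem:norm}. The element
$\sum_i\sigma^i\otimes\sigma^im'$ of $\ZZ[W/C]\otimes M$ is
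$W$-invariant, and the map $(\sigma^{-1}-1)\otimes1$ sends it to
$$\sum_{i=0}^{p-1}\sigma^i\otimes\sigma^i(\sigma-1)m'=N_W(1\otimes m).$$
So $\delta_1[m]$ lifts to $\hH^0(W,\ZZ[W/C]\otimes M)$, which gives
$\delta_2\delta_1[m]=0$. This proves the first statement. The second
follows from Theorem~\ref{thm:algebra}, since
$M_k=E^0(BA)\otimes_{E^0}k$.
\end{proof}

\section{Modules of Height Two}
\label{sect:height2}

In this section we regard $W=\FF_q$ as a subfield of $k$, and we prove
the following:

\begin{thm}
\label{thm:summand}
Let $A$ be one of the modules in Theorem~\ref{thm:extensions}. Then
$\Omega^4k$ is a direct summand of the $kW$-module $T(A)$.
\end{thm}

We first need a way to recognize $\Omega^2k$. The functions $w\mapsto
w^i$ with $0\leq i<q$ form a basis for the space of functions $W\to k$.
Let $d_0,\dots,d_{q-1}$ be the dual basis of $kW$, so that the group
element $w$ is
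$$[w]=\sum_{i=0}^{q-1}w^id_i.$$
Thus $d_ia$ is the coefficient of $w^i$ in $[w]a$, for any element $a$
of a $kW$-module. Comparing coefficients in $[w][w']=[w+w']$, we see
that $d_id_j=\binom{i+j}{i}d_{i+j}$ if $i+j<q$, and that $d_id_j=0$
otherwise. Put $\xi=d_1$ and $\eta=d_p$. By the theorems of Lucas and
Wilson, we have
$$kW=k[\xi,\eta]/(\xi^p,\eta^p),\qquad \xi^{p-1}=-d_{p-1},\qquad
\eta^{p-1}=-d_{q-p}.$$

\begin{lem}
\label{lem:recognition}
Let $J$ be a $kW$-module of dimension $q+1$. Suppose that
$a_1,a_2,a_3\in J$ satisfy
\begin{equation}
\label{eqn:relations}
\xi a_1=0,\qquad \eta a_1=\xi^{p-1}a_2,\qquad
\eta^{p-1}a_2=-\xi a_3,\qquad \eta a_3=0,
\end{equation}
and that $\eta^{p-1}a_1$ and $\xi^{p-1}a_3$ are linearly independent.
Then $J\iso\Omega^2k$.
\end{lem}

\begin{proof}
The minimal resolution of $k$ is the tensor product of the periodic
resolutions over $k[\xi]/(\xi^p)$ and $k[\eta]/(\eta^p)$. It shows that
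$\Omega^2k$ is the submodule of $(kW)^2$ generated by
$$g_1=(\xi^{p-1},0),\qquad g_2=(\eta,-\xi),\qquad g_3=(0,\eta^{p-1}),$$
and that (\ref{eqn:relations}) is a set of defining relations for these
generators. So there is a map $\Omega^2k\to J$ sending $g_i$ to $a_i$.
The socle of $\Omega^2k$ is spanned by $\eta^{p-1}g_1$ and
$\xi^{p-1}g_3$, so this map is injective. Finally,
$\dim\Omega^2k=2q-(q-1)=q+1$.
\end{proof}

We also need the first terms of the Honda law. From its logarithm we get
$$F(u,v)=u+v+\gamma(u,v)+(\text{terms of degree at least }2q-1),$$
where $\gamma$ is the reduction of $-\bigl((u+v)^q-u^q-v^q\bigr)/p$.
Since $\frac1p\binom qj=\frac pj\binom{q-1}{j-1}$ and
$\binom{q-1}{j-1}\equiv(-1)^{j-1}$ modulo $p$, this is
\begin{equation}
\label{eqn:gamma}
\gamma(u,v)=\sum_{i=1}^{p-1}\frac{(-1)^i}{i}\,u^{pi}v^{q-pi}.
\end{equation}

\begin{pro}
\label{pro:R}
Let $R=k[x,y]/(x^q,y^q)$, and let $w\in W$ act on $R$ by the algebra
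automorphism with $x\mapsto x$ and $y\mapsto F(wx,y)$. Then $\Omega^2k$
is a direct summand of $R$.
\end{pro}

\begin{proof}
The ring $R$ is zero in degrees above $2q-2$. So
$[w]y=y+wx+\gamma(wx,y)$ and $\gamma(wx,y)^2=0$, which gives
\begin{equation}
\label{eqn:power}
[w]y^j=(y+wx)^j+j\,(y+wx)^{j-1}\gamma(wx,y).
\end{equation}
Here $w$ occurs only through $wx$, so no power $w^i$ with $i\geq q$
appears. The action preserves degrees modulo $q-1$. Let $J$ be the
summand formed by the degrees congruent to $q-p$. It is the sum of the
homogeneous parts of degrees $q-p$ and $2q-p-1$, which have dimensions
$q-p+1$ and $p$. So $\dim J=q+1$. We apply
Lemma~\ref{lem:recognition} to
$$a_1=y^{q-p},\qquad a_2=xy^{q-p-1},\qquad a_3=x^{q-p}y^{q-1}.$$

By Equation~\ref{eqn:power}, we have $[w]a_1=(y^p+w^px^p)^{p-1}$. Hence
$$\xi a_1=0,\qquad \eta a_1=-x^py^{q-2p},\qquad
\eta^{p-1}a_1=-x^{q-p}.$$
Since $x^p$ divides $\gamma(wx,y)$, we have
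$$[w]a_3=x^{q-p}(y+wx)^{q-1}=\sum_{i=0}^{p-1}(-w)^ix^{q-p+i}y^{q-1-i}.$$
Hence
$$\eta a_3=0,\qquad \xi a_3=-x^{q-p+1}y^{q-2},\qquad
\xi^{p-1}a_3=-x^{q-1}y^{q-p}.$$
Finally,
$$[w]a_2=x(y+wx)^{q-p-1}-x(y+wx)^{q-p-2}\gamma(wx,y).$$
Only the first term contributes to the coefficient of $w^{p-1}$, and
$\binom{q-p-1}{p-1}\equiv1$ modulo $p$. So
$$\xi^{p-1}a_2=-x^py^{q-2p}=\eta a_1.$$
Only the second term contributes to the coefficient of $w^{q-p}$. By
Equation~\ref{eqn:gamma}, this coefficient is $x^{q-p+1}y^{q-2}$ times
$$-\sum_{i=1}^{p-1}\frac{(-1)^i}{i}\binom{q-p-2}{q-p-pi}.$$
We have $q-p-2=(p-2)+p(p-2)$ and $q-p-pi=p(p-1-i)$. So by Lucas's
theorem, the binomial coefficient is congruent to
$$\binom{p-2}{p-1-i}=\binom{p-2}{i-1}\equiv(-1)^{i-1}i\pmod p.$$
The expression above is therefore $p-1=-1$, and we get
$$\eta^{p-1}a_2=x^{q-p+1}y^{q-2}=-\xi a_3.$$
All the hypotheses of Lemma~\ref{lem:recognition} hold, so
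$J\iso\Omega^2k$.
\end{proof}

\begin{ex}
\label{ex:p=2}
For $p=2$, we have $R=k[x,y]/(x^4,y^4)$ and
$[w]y=y+wx+w^2x^2y^2$. The module $J$ has basis $y^2$, $xy$, $x^2y^3$,
$x^2$, $x^3y^2$. The last two elements are fixed, and
\begin{align*}
[w]\,y^2&=y^2+w^2x^2,\\
[w]\,xy&=xy+wx^2+w^2x^3y^2,\\
[w]\,x^2y^3&=x^2y^3+wx^3y^2.
\end{align*}
The term $w^2x^3y^2$ comes from the formal group law. Without it, $J$
would be the sum of two modules of dimensions three and two.
\end{ex}

For the $\ZZ/4$-lattice the calculation is similar.

\begin{pro}
\label{pro:R'}
Let $p=2$ and $R'=k[z]/(z^{16})$, and let $w\in W$ act on $R'$ by the
algebra automorphism with $z\mapsto F(z,wz^4)$. Then $\Omega^2k$ is a
direct summand of $R'$.
\end{pro}

\begin{proof}
The derivative of the logarithm of the Honda law is $1$ modulo $2$, so
$v$ is the only monomial of $F(u,v)$ which is linear in $v$. All
monomials of $F$ have degree $1$ modulo $3$, and $F(0,v)=v$. Together
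with Equation~\ref{eqn:gamma}, this gives
$$[w]z\equiv z+wz^4+w^2z^{10}\pmod{z^{13}}.$$
The action preserves degrees modulo $3$, so $z^2,z^5,z^8,z^{11},z^{14}$
span a direct summand. The elements $z^4$, $z^8$ and $z^{14}$ are fixed,
and
\begin{align*}
[w]z^2&=z^2+w^2z^8,\\
[w]z^5&=z^5+wz^8+w^2z^{14},\\
[w]z^{11}&=z^{11}+wz^{14}.
\end{align*}
So Lemma~\ref{lem:recognition} applies with $a_1=z^2$, $a_2=z^5$ and
$a_3=z^{11}$.
\end{proof}

It remains to diagonalize the binding operator. For a $kW$-module $U$,
let $U^{\phi}$ denote its twist by the automorphism $w\mapsto w^p$ of
$W$. Our conventions for left and right actions on functions affect
$T(A)$ only by the twist $w\mapsto -w$, which does not change the
statement to be proved.

\begin{proof}[Proof of Theorem~\ref{thm:summand}]
Consider case (i). The group scheme $\Gamma[p]$ has coordinate ring
$k[x]/(x^q)$. For $\lambda\in\FF_q$, the map $x\mapsto\lambda x$ is an
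endomorphism of $\Gamma$, and
$F(\lambda x,\mu x)\equiv(\lambda+\mu)x$ modulo $x^q$. So the points of
$\Gamma[p]$ over any $k$-algebra form an $\FF_q$-vector space. Since
$\FF_q\otimes_{\FF_p}\FF_q\iso\FF_q\times\FF_q$, the map
$$A\otimes\Gamma[p]\to\Gamma[p]^2\times\Gamma[p]^2,\qquad
(a,b)\otimes g\mapsto\bigl((ag,bg),(a^pg,b^pg)\bigr)$$
is an isomorphism of group schemes. The element $w$ acts on the first
factor by $(x,y)\mapsto(x,F(wx,y))$, and on the second factor by the
same formula with $w^p$ in place of $w$. Thus
$$T(A)\iso R\otimes R^{\phi}.$$

Now consider case (ii). The map $z\mapsto\omega z$ is an automorphism of
$\Gamma$ of order three. The ring $\End(\Gamma)$ has no zero divisors,
so this automorphism defines an action of $\ZZ[\omega]$ on $\Gamma$.
Let $a\mapsto\bar a$ denote conjugation in $\ZZ[\omega]$. Since
$\omega-\bar\omega$ is a unit modulo $4$, the map
$$A\otimes\Gamma[4]\to\Gamma[4]\times\Gamma[4],\qquad
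a\otimes g\mapsto(ag,\bar ag)$$
is an isomorphism. The coordinate ring of $\Gamma[4]$ is $R'$. Since
$[2](z)=z^4$, the element $1+2w$ acts on the first factor by
$z\mapsto F(z,wz^4)$, and on the second by $z\mapsto F(z,w^2z^4)$. Thus
$$T(A)\iso R'\otimes (R')^{\phi}.$$

We have $(\Omega^2k)^\phi\iso\Omega^2k$. So by Propositions~\ref{pro:R}
and~\ref{pro:R'}, the module $\Omega^2k\otimes\Omega^2k$ is a direct
summand of $T(A)$ in both cases. The theorem follows from
Equation~\ref{eqn:syzygy}.
\end{proof}

\section{Extensions with Odd Morava $K$-Theory}
\label{sect:proofs}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:extensions}]
The group $A$ is even by (E2). By Theorem~\ref{thm:summand} and
Lemma~\ref{lem:localfactor}, the $kW$-module $E^0(BA)\otimes_{E^0}k$ has
$\Omega^4k$ as a direct summand. So $G$ is not even, by
Theorem~\ref{thm:criterion}.
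\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write the elements of $G$ as
$$\left[\begin{matrix}1&w&b\cr0&1&a\cr0&0&1\end{matrix}\right].$$
The matrices with $w=0$ form a normal subgroup $A\iso\FF_q\oplus\FF_q$
with quotient $W$, and conjugation by $w$ sends $(a,b)$ to $(a,b+wa)$.
This is case (i) of Theorem~\ref{thm:extensions}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:64}]
For $p=2$, the group in Theorem~\ref{thm:main} has order $64$. Schuster
\cite{Schuster} proved that every group of order $32$ is even. Every
smaller $2$-group is a retract of a group of order $32$, so it is even
too. Finally, the transfer shows that $K(n)^*(BG)$ embeds in the Morava
$K$-theory of a Sylow $2$-subgroup of $G$. So a finite group which is
not even has order divisible by $64$.
\end{proof}

\begin{rem}
Euler classes of complex representations, and their transfers, have even
degree. So the groups in Theorem~\ref{thm:extensions} are not good in
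the sense of \cite{HKR}, that is, their Morava $K$-theory is not spanned
by transferred Euler classes. The same holds for every finite group
which has one of them as a retract, such as the group of upper
unitriangular $m\times m$ matrices over $\FF_{p^2}$ for any $m\geq3$.
\end{rem}

Our argument shows that odd degree classes exist, but it does not
determine the rank of $K(n)^{\rm odd}(BG)$. It also uses both
embeddings of $\FF_{p^2}$ in $k$, as Remark~\ref{rem:omega2} explains.
We have not decided whether the Sylow $p$-subgroups of $SL_3(\FF_{p^d})$
are even for $d\geq3$, or exactly which groups of order $64$ are even.
Theorem~\ref{thm:criterion} gives a test that can be applied to many of
the latter by linear algebra.

\end{document}
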